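\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}

\title{Extremal K\"ahler metrics on GIT quotients with large multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a representation of a connected reductive group $G$. We prove that the free projective GIT quotients of $V^{\oplus N}$ carry extremal K\"ahler metrics once $N$ is large, uniformly for K\"ahler classes in a compact subset of the big cone. Such a class contains a constant scalar curvature metric exactly when two explicit barycenters coincide. When $G$ is a torus, one bound on $N$ works for all classes. Thus every projective toric manifold acquires an extremal metric in every K\"ahler class after its Cox coordinates are repeated sufficiently many times.
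\end{abstract}

\maketitle

\section{Introduction}

The problem of finding an extremal metric in a given K\"ahler class goes back to Calabi \cite{Cal82}. For toric manifolds, Donaldson \cite{Don02} recast it as an inequality for convex functions on a polytope. Delcroix \cite{Del23}, with an appendix by Odaka, did the same for constant scalar curvature K\"ahler (cscK) metrics on spherical manifolds. He also reduced the inequality to a barycenter condition, under a positivity assumption suited to polarizations near the anticanonical one. On an arbitrary polarized manifold, the existence of a cscK metric is now known to be equivalent to uniform versions of K-stability \cite{BJ25,DZ25,Tru26}. An example of Liu (see \cite{TZ26}) shows that K-polystability alone is not enough.

The remaining difficulty is to decide stability for polarizations far from the anticanonical one; see \cite{Del25}. This is hard even for toric manifolds, which can be unstable \cite{Don02,HSY24}. Following Chen and Cheng \cite{CC21}, a manifold with an extremal metric in every K\"ahler class is called a \emph{Calabi dream manifold}. The rational examples known to us come from flag manifolds, from Calabi's ansatz and its extensions, or from actions of small cohomogeneity; see for instance \cite{Cal82,ACGT08,Del20,Jub26}. We show here that, for quotients of vector spaces, all obstructions to extremal metrics disappear when the multiplicities are large.

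Let $G$ be a connected reductive group with a faithful representation $V=V_1\oplus\dots\oplus V_p$. The $V_i$ are irreducible of dimension $d_i$, and need not be distinct. We assume that some central one-parameter subgroup acts with positive weights. For $N>\max d_i$ and a real character $\chi$, set
\[
X_{N,\chi}=V^{\oplus N}/\!\!/_{\chi}\,G .
\]
In Section~\ref{sec_quot} we recall two open cones $\cC^{\reg}\subset\cC$ of real characters, both independent of $N$. For $\chi\in\cC^{\reg}$, the group $G$ acts freely on the semistable locus, and $X_{N,\chi}$ is a projective manifold whose second cohomology is the space of real characters. Its big cone is $\cC$, and its K\"ahler cone is the component of $\cC^{\reg}$ containing $\chi$.

\begin{thm}\label{thm_main}
For every compact set $\cK\subset\cC$ there is an $N_0$ such that, for all $N\ge N_0$ and all $\chi\in\cK\cap\cC^{\reg}$, the K\"ahler class $\chi$ on $X_{N,\chi}$ contains an extremal metric.
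\end{thm}

The set $\cK$ may cross GIT walls. In particular, if every non-zero nef class on $X_{N,\chi}$ is big, then $X_{N,\chi}$ is a Calabi dream manifold for large $N$. For tori we also reach the boundary of the big cone.

\begin{thm}\label{thm_toric}
Assume that $G$ is a torus. There is an $N_0$, depending only on $V$, such that the moment polytope of $X_{N,\chi}$ is uniformly relatively K-stable for all $N\ge N_0$ and all $\chi\in\cC$.

In particular, let $\C^p/\!\!/G$ be the Cox presentation of any projective toric manifold. For $N\ge N_0$, the toric manifold $(\C^p)^{\oplus N}/\!\!/G$, which has the same K\"ahler cone, has an extremal metric in every K\"ahler class.
\end{thm}

The cscK problem thus becomes a finite computation. Let $\Delta$ be the convex set of tuples $\rho=(\rho_i)$ of non-negative Hermitian endomorphisms of the $V_i$ with moment $\chi$, defined in \eqref{eq_Delta}. Put
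\begin{equation}\label{eq_weights}
v_N(\rho)=\prod_i(\det\rho_i)^{N-d_i},\qquad s_N(\rho)=N\sum_i(N-d_i)\tr\rho_i^{-1}.
\end{equation}

\begin{cor}\label{cor_csck}
Let $N$ and $\chi\in\cC^{\reg}$ be as in either theorem. The class $\chi$ contains a cscK metric if and only if the barycenters of $\Delta$ for $v_N\,d\rho$ and $s_Nv_N\,d\rho$ coincide. For rational $\chi$, this is equivalent to K-polystability. It always holds if the center of $G$ has dimension $p$.
\end{cor}

The mechanism is easiest to see when $G$ is a torus. Then $X_{N,\chi}$ is horospherical under $\GL_N^p$. Written for convex functions, the relative version of the functional of \cite{Del23} is
\[
f\longmapsto\int_\Delta f\,(s_N-A_N)\,v_N\,d\rho ,
\]
where $A_N$ is the $L^2(v_N\,d\rho)$-projection of $s_N$ to affine functions. As $N$ grows, $v_N$ concentrates at one point. After rescaling, it becomes a Gaussian measure, and $s_N-A_N$ becomes a positive definite quadratic form minus its mean. The limiting functional is non-negative on convex functions, by a Gaussian correlation inequality of Hu \cite{Hu97}.

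Two obstacles stand between this observation and the theorems. First, for non-abelian $G$ the manifold is almost homogeneous but in general not spherical, and there is no description by convex functions. We construct instead a reference metric whose scalar curvature has the shape of the Gaussian model. We combine it with a non-abelian form of the radial integration by parts of \cite{ZZ08,Del23}. Second, near the boundary of $\cC$ the eigenvalues of the quadratic form have different orders of magnitude, with ratios that are not controlled by $N$. For tori we handle this by an induction on the scales. We do not know whether Theorem~\ref{thm_main} holds uniformly on all of $\cC$ for non-abelian $G$, and we do not estimate $N_0$.

Sections~\ref{sec_ext} and~\ref{sec_quot} contain background material. We compute the scalar curvature of invariant metrics in Section~\ref{sec_scal} and derive a sufficient condition for existence in Section~\ref{sec_crit}. Section~\ref{sec_check} verifies this condition and proves Theorem~\ref{thm_main}. Section~\ref{sec_restate} reduces Theorem~\ref{thm_toric} to a convex geometric statement, which is proved in Section~\ref{sec_convex}. Section~\ref{sec_ex} gives the corollary and some examples.

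\section{Background on extremal metrics}\label{sec_ext}

Let $(X,\omega)$ be a compact K\"ahler manifold with $b_1(X)=0$. We write $dV$ for the volume form normalized to have mass one, $\square=g^{j\bar k}\partial_j\partial_{\bar k}$, and $S=g^{j\bar k}R_{j\bar k}$. The real part of the Hermitian product of $(1,0)$-forms is denoted by $(\cdot,\cdot)$.

Let $T$ be a compact torus of holomorphic isometries. Let $A$ be the $L^2$-projection of $S$ to the affine functions of the $T$-moment map. On $T$-invariant potentials, the Monge--Amp\`ere energy and the modified K-energy vanish at $0$ and satisfy
\[
\frac{d}{dt}\mathcal E(\varphi_t)=\int_X\dot\varphi_t\,dV_t,\qquad
\frac{d}{dt}\cM_T(\varphi_t)=-\int_X\dot\varphi_t\,(S_t-A_t)\,dV_t .
\]
Set $J(\varphi)=\int\varphi\,dV-\mathcal E(\varphi)$. The functional $\cM_T$ is invariant under $T^\C$ and under adding constants.

\begin{thm}[Chen--Cheng \cite{CC21}, He \cite{He19}]\label{thm_He}
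Let $U$ be a compact connected group of holomorphic isometries with $T$ in its center. Assume that every $U$-invariant holomorphic vector field comes from $T^\C$. Suppose that, for some $c,C>0$,
\[
\cM_T(\varphi)\ge c\inf_{\sigma\in T^\C}J(\sigma\cdot\varphi)-C
\]
for all $U$-invariant K\"ahler potentials. Then $[\omega]$ contains an extremal metric.
\end{thm}

He's theorem \cite[Theorem~3.1]{He19} is stated for a maximal compact group of automorphisms. To deduce the form above, choose such a group containing $U$. Its extremal vector field is $U$-invariant, hence comes from $T$, so its modified K-energy is $\cM_T$.

A polytope $\Pi$ with boundary measure $d\sigma$ has a Donaldson functional
\[
\cL(F)=\int_{\partial\Pi}F\,d\sigma-\int_\Pi AF ,
\]
where the affine function $A$ is chosen so that $\cL$ vanishes on affine functions. The polytope is \emph{uniformly relatively K-stable} if $\cL(F)\ge\varepsilon\int_{\partial\Pi}F\,d\sigma$ for some $\varepsilon>0$ and all continuous convex $F\ge0$ vanishing at a fixed interior point. For the Delzant polytope of any K\"ahler class, this implies that the class contains an extremal metric; see \cite{Apo22}.

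\section{Background on quotients of vector spaces}\label{sec_quot}

\subsection{Main notions}
We use the standard theory of K\"ahler and GIT quotients \cite{Kir84,Kin94,HK00}. Choose a maximal compact subgroup $K\subset G$ and invariant Hermitian products on the $V_i$. Set $H=\prod\GL(V_i)$. Let $\cH$ be the space of tuples of Hermitian endomorphisms of the $V_i$, with the product $\langle a,b\rangle=\sum\tr(a_ib_i)$. By Schur's lemma, its $K$-fixed elements are the tuples of scalars, which we simply call \emph{scalar}. Put
\[
\fp=\sqrt{-1}\operatorname{Lie}K\subset\cH,\qquad E=\fp^\perp,\qquad r=\dim E .
\]
Real characters are identified with $\fp^K$. For $\chi\in\fp^K$ let
\begin{equation}\label{eq_Delta}
\Delta=\{\rho\in\cH\mid\rho\ge0,\ \pr_\fp\rho=\chi\}.
\end{equation}
This set is compact, since $\fp$ contains a positive definite element. Let $\cC$ be the cone of those $\chi$ for which $\Delta$ contains a positive definite element.

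For $\chi\in\cC$, the strictly concave function $h(\rho)=\sum\log\det\rho_i$ has a unique maximum point $\ell$ on $\Delta$. It depends smoothly on $\chi$ and is $K$-fixed, hence scalar. The critical point equation reads
\begin{equation}\label{eq_center}
\ell^{-1}\in\fp .
\end{equation}

Write $W=V^{\oplus N}=\bigoplus\Hom(\C^N,V_i)$ and $zz^*=(z_iz_i^*)$. The moment map of $K$ is $\mu(z)=\pr_\fp(zz^*)$. Let $\cC^{\reg}$ be the set of $\chi\in\cC$ such that $K$ acts freely on $\mu^{-1}(\chi)$. The stabilizer of $z$ depends only on the image of $zz^*$, so this condition does not depend on $N$. For $\chi\in\cC^{\reg}$,
\[
X=X_{N,\chi}=\mu^{-1}(\chi)/K=W^s/G,\qquad W^s=G\cdot\mu^{-1}(\chi).
\]

The group $\GL_N^p$ commutes with $G$, so it preserves the stable locus $W^s$. It is transitive on the set $W^\circ$ where all $z_i$ are surjective, and $W^\circ$ meets $\mu^{-1}(\chi)$. Hence $W^\circ\subset W^s$, and $X^\circ=W^\circ/G$ is an open orbit in $X$. The complement of $W^\circ$ has codimension at least two. Therefore $H^2(X,\R)=\fp^K$, and the sections of line bundles on $X$ are the semi-invariant polynomials on $W$. The descriptions of the big and K\"ahler cones given in the introduction follow as in \cite{HK00}. We suppress the factor $2\pi$ in cohomology classes.

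We set $U=\mathrm U(N)^p$ and let $T$ be its center. Choose orthonormal bases of the $V_i$. The stabilizer of $o=[(1,0)]\in X^\circ$ contains $G\times\prod\GL_{N-d_i}$, and
\[
T_oX=(\operatorname{Lie}H/\operatorname{Lie}G)\oplus\bigoplus_i\Hom(\C^{N-d_i},V_i).
\]
The fixed vectors in this space come from scalars. Thus every $U$-invariant holomorphic vector field comes from $T^\C$, as Theorem~\ref{thm_He} requires.

\subsection{Curvature of a quotient}
Let $\ddb\Phi_W$ be a K\"ahler metric on $W$, with $\Phi_W$ invariant under $K$. Its Hamiltonians are $\mu_\xi(z)=\frac{d}{dt}\big|_0\Phi_W(e^{t\xi/2}z)$, for $\xi\in\fp$. Assume that $K$ acts freely at level $\chi$. The pull-back of the reduced metric has the potential
\begin{equation}\label{eq_BG}
\widetilde\Phi(z)=\min_{\xi\in\fp}\big(\Phi_W(e^{\xi/2}z)-\langle\chi,\xi\rangle\big);
\end{equation}
see \cite{BG97}. The next inequality follows from a classical curvature formula \cite{Kob87}, whose proof we include.

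\begin{lem}\label{lem_curv}
Let $z$ lie in the level set, and let $(e_j)$ be a unitary basis of the orthogonal complement of $T_z(Gz)$. For every $\xi\in\fp$, the scalar curvature of the quotient at $[z]$ satisfies
\[
S\ge\sum_{j,k}R^W(e_j,\bar e_j,e_k,\bar e_k)+2\sum_j\partial\bar\partial\mu_\xi(e_j,\bar e_j)-|\partial\mu_\xi|^2 .
\]
\end{lem}

\begin{proof}
Since $\chi$ is central, the Hermitian products of the $\partial\mu_\xi$ at $z$ are real. Choose a basis $\mu_a$ of the Hamiltonians with $\partial\mu_a$ orthonormal at $z$, and let $B_a$ be the restriction of $\partial\bar\partial\mu_a$ to the span of the $e_j$. Take K\"ahler normal coordinates at $z$ and restrict to the linear slice spanned by the $e_j$. The $(2,0)$-Hessian of $\mu_a$ vanishes, so $\mu_a(w)-\mu_a(0)=B_a(w,\bar w)+O(|w|^3)$ on the slice. Up to pluriharmonic terms, \eqref{eq_BG} becomes
\[
|w|^2-\tfrac14R^W(w,\bar w,w,\bar w)-\tfrac12\sum_aB_a(w,\bar w)^2+O(|w|^5).
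\]
Hence $S=\sum R^W(e_j,\bar e_j,e_k,\bar e_k)+\sum_a\big((\tr B_a)^2+|B_a|^2\big)$. Write $\mu_\xi=\sum c_a\mu_a$ and use $(\tr B_a)^2\ge2c_a\tr B_a-c_a^2$.
\end{proof}

\subsection{Two functions of one variable}
For $t>-\sqrt n$, put
\[
\psi(t)=\sqrt n\,t-n\log(1+t/\sqrt n),\qquad g(t)=\frac{t^2}{1+t/\sqrt n},
\]
and set both equal to $+\infty$ otherwise. They are convex and tend locally uniformly to $t^2/2$ and $t^2$ as $n\to\infty$. Direct computation gives
\begin{equation}\label{eq_elem}
\psi'(t)=t-g(t)/\sqrt n,\qquad(1+t/\sqrt n)^{-1}\le2+g(t)/n .
\end{equation}
For each $k$ and all large $n$, we also have
\begin{equation}\label{eq_dom}
(1+|t|+g(t))^ke^{-\psi(t)}\le C_ke^{-|t|}\qquad(t>-\sqrt n).
\end{equation}
Indeed, for $t\ge-\sqrt n/2$ we have $g\le2t^2$, and $\psi\ge2|t|-C$ by convexity. Otherwise set $u=1+t/\sqrt n<1/2$. Then $g\le n/u$ and $e^{-\psi}=(ue^{1-u})^n$, so the left side is at most $(Cn)^k(\sqrt e/2)^{n-k}$.

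\section{Scalar curvature of invariant metrics}\label{sec_scal}

\subsection{From a metric to a function on a symmetric space}
Let $P\subset\cH$ be the symmetric space of positive definite tuples, on which $H$ acts by $\rho\mapsto g\rho g^*$. The map $z\mapsto zz^*$ identifies $U$-invariant functions on $X^\circ$ with $G$-invariant functions on $P$.

Let $\omega$ be a $U$-invariant K\"ahler form in the class $\chi$. Its pull-back to $W^s$ has a $U$-invariant potential $\widetilde\Phi$ which differs from \eqref{eq_BG} by a function on $X$. Since $\pr_\fp\ell=\chi$, we can write on $W^\circ$
\[
\widetilde\Phi(z)=\sum_i\ell_i\log\det z_iz_i^*+\Phi(zz^*),
\]
where $\Phi$ is $G$-invariant. As a function on $X^\circ$, $\Phi$ tends to $+\infty$ at $X\setminus X^\circ$.

The manifold $Y=G\backslash H$ has dimension $r$ and embeds in $X^\circ$ by $g\mapsto[(g,0)]$. It meets every $U$-orbit of $X^\circ$. For a $G$-invariant function $F$ on $P$, define $m_F\colon Y\to\cH$ by
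\[
\langle m_F(g),a\rangle=\frac{d}{dt}\Big|_0F\big(g(1+ta)g^*\big).
\]
As $\ell^{-1}$ is scalar, \eqref{eq_center} gives
\begin{equation}\label{eq_orth}
\langle m_F,\ell^{-1}\rangle=0 .
\end{equation}
Set $m=\ell+m_\Phi$. In the coordinates $z=g(1+\zeta,\eta)$ we have $zz^*=g\big((1+\zeta)(1+\zeta)^*+\eta\eta^*\big)g^*$. Thus, along $Y$, the metric is the orthogonal sum of $\omega_Y=\ddb\Phi(gg^*)$ and of the form $\sum\tr(m_i\eta_i\eta_i^*)$.

Positivity on $X^\circ$ therefore means that $\omega_Y>0$ and $m>0$, a condition independent of $N$. It implies that $\Phi$ is convex along the geodesics $t\mapsto ge^{ta}g^*$ of $P$. For invariant $F$ we also get
\begin{equation}\label{eq_lap}
\square F=\square_YF+\sum_i(N-d_i)\tr(m_i^{-1}m_{F,i}).
\end{equation}

Call a function $u$ on $P$ \emph{spectral} if it depends only on the eigenvalues of each component. Then $u(m)$ extends to a $U$-invariant function on $X^\circ$. The map $m$ is a moment map for the right action of $\prod\mathrm U(V_i)$ on $Y$, so
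\begin{equation}\label{eq_grad}
(\partial u(m),\partial F)=\langle\nabla u(m),m_F\rangle .
\end{equation}

The $U$-moment map defined by $\widetilde\Phi$ has components $\operatorname{diag}(m_i,0)$ along $Y$. At any point $[z]$, its $i$-th component has rank at most that of $z_i$, because $\GL(\ker z_i)$ fixes $z$. Hence $\prod\det m_i\to0$ at $X\setminus X^\circ$. So if $u$ has compact support in $P$, then $u(m)$ has compact support in $X^\circ$. The functions $\tr m_i$ are the components of the $T$-moment map and are smooth on $X$.

Let $\varphi_t$ be a smooth path of invariant K\"ahler potentials. Let $u$ be a smooth spectral function that is compactly supported, or affine in the traces. By \eqref{eq_grad}, $\frac d{dt}u(m_t)=(\partial u(m_t),\partial\dot\varphi_t)_t$. Integration by parts gives, for smooth functions $F_t$,
\begin{equation}\label{eq_transport}
\frac d{dt}\int F_t\,u(m_t)\,dV_t=\int\big(\dot F_t-(\partial F_t,\partial\dot\varphi_t)_t\big)\,u(m_t)\,dV_t .
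\end{equation}

\subsection{The formula}
Recall that $A_N$ is the $L^2(\Delta,v_N\,d\rho)$-projection of $s_N$ to affine functions. It is $K$-invariant, so it is an affine function of the traces $\tr\rho_i$.

\begin{prop}\label{prop_scal}
Let $\nu_Y$ be an $H$-invariant volume form on $Y$. On $X^\circ$,
\[
S=s_N(m)-\square F,\qquad F=\sum_i(N-d_i)\log\det m_i+\log(\omega_Y^r/\nu_Y).
\]
Moreover $A=A_N(m)$.
\end{prop}

\begin{proof}
The form $|dz|^2/\prod(\det z_iz_i^*)^N$ on $W^\circ$ is invariant under $H\times U$. Contracting it with a basis of $\operatorname{Lie}G$ gives a volume form $\nu$ on $X^\circ$, invariant under $U$ and $T^\C$. Along $Y$ it is a constant multiple of $\nu_Y|d\eta|^2$, so $F=\log(dV/\nu)$ up to a constant. The Ricci form of $\nu$ is $N\sum\ddb\log\det z_iz_i^*$, whose trace is $s_N(m)$. This proves the first formula.

Locally on $X$, the function $F$ is a smooth function plus $N\log\sum|f_j|^2$, where the $f_j$ are holomorphic with common zeros in codimension at least two. Hence $F\in W^{1,1}$, and $\ddb F$ puts no mass on $X\setminus X^\circ$. Let $a$ be an affine function of the $\tr m_i$. Its gradient flow preserves $\nu$, so $(\partial a,\partial F)=\square a$ on $X^\circ$. Therefore
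\[
\int a\,\square F\,dV=-\int\square a\,dV=0,
\]
and $A$ is the projection of $s_N(m)$.

By \eqref{eq_transport} with $F_t=1$, the distribution of the eigenvalues of $m$ under $dV$ does not depend on $\omega$. For the reduction of the flat metric, they are the eigenvalues of $zz^*$ with $z\in\mu^{-1}(\chi)$. The map $z\mapsto zz^*$ pushes Lebesgue measure forward to a multiple of $v_N\,d\rho$. Restricting to the level $\chi$, the distribution is that given by $v_N\,d\rho$ on $\Delta$, normalized. Hence $A=A_N(m)$.
\end{proof}

\section{A sufficient condition for existence}\label{sec_crit}

For a smooth spectral function $u\ge0$ with compact support in $P$, set
\begin{equation}\label{eq_w}
w_u(m)=u(m)\Big(\sum_i(N-d_i)\tr(\ell_im_i^{-1}-1)-r-1\Big)-\langle\nabla u(m),m-\ell\rangle .
\end{equation}

\begin{thm}\label{thm_crit}
Suppose that some $U$-invariant K\"ahler form $\omega$ in the class $\chi$ satisfies
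\[
S-A\ge w_u(m)+c\quad\text{on }X^\circ,
\]
for some such $u$ and some $c>0$. Then the class contains an extremal metric.
\end{thm}

\begin{proof}
Let $\varphi$ be a $U$-invariant K\"ahler potential for $\omega$. The constants below do not depend on $\varphi$.

We first normalize $\varphi$. The set where $\Phi+\varphi$ is minimal on $P$ is non-empty, closed, convex and $K$-invariant. Its nearest point to $1$ is $K$-fixed, hence scalar. After acting by $T^\C$ and adding a constant, we may thus assume that
\[
\Phi+\varphi\ge0,\qquad(\Phi+\varphi)(1)=0 .
\]
Then $\varphi$ has the fixed value $-\Phi(1)$ on the orbit $U\cdot o$. This orbit is a real analytic generic submanifold, since the orbit of $U^\C$ is open. It is therefore not pluripolar, and $\sup\varphi\le C_0$ by \cite{GZ05}.

Join $0$ to $\varphi$ by Chen's $\epsilon$-geodesics \cite{Che00}, which solve
\[
(\ddot\varphi_t-|\partial\dot\varphi_t|_t^2)\,dV_t=\epsilon\,dV .
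\]
They are smooth and $U$-invariant, and converge in $C^1$ to the weak geodesic. Let $-f$ be the initial velocity of the weak geodesic. Convexity in $t$ gives $f\ge-\varphi\ge-C_0$.

Apply \eqref{eq_transport} with $F_t=\dot\varphi_t$. For each weight $w$ allowed there, it shows that
\begin{equation}\label{eq_conserved}
\int\dot\varphi_t\,w(m_t)\,dV_t\longrightarrow-\int f\,w(m)\,dV\qquad(\epsilon\to0),
\end{equation}
uniformly in $t$. With $w=1$ we get $\mathcal E(\varphi)=-\int f\,dV$. Let $\bar S$ be the mean of $S$. By the convexity theorem and the slope inequality of Berman and Berndtsson \cite{BB17}, the K-energy of $\varphi$ is at least $\int f(S-\bar S)\,dV$. Combining this with \eqref{eq_conserved} for $w=A_N-\bar S$ yields
\begin{equation}\label{eq_slope}
\cM_T(\varphi)\ge\int f\,(S-A)\,dV .
\end{equation}

Next apply \eqref{eq_transport} with $F_t=\Phi_t=\Phi+\varphi_t$. Integrating by parts and using \eqref{eq_lap} and \eqref{eq_grad},
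\[
\frac d{dt}\int\Phi_t\,u(m_t)\,dV_t=\int\dot\varphi_t\big(u+u\,\square_t\Phi_t+(\partial u,\partial\Phi_t)_t\big)\,dV_t=-\int\dot\varphi_t\,w_u(m_t)\,dV_t .
\]
Integrate in $t$ and let $\epsilon\to0$. Since $\Phi_1\ge0$, we obtain
\[
\int f\,w_u(m)\,dV\ge-\int\Phi\,u(m)\,dV .
\]
Finally, $S-A$ has mean zero and $f+C_0\ge0$. So \eqref{eq_slope} and the hypothesis give
\[
\cM_T(\varphi)\ge\int(f+C_0)\big(w_u(m)+c\big)\,dV\ge-c\,\mathcal E(\varphi)-C\ge c\,J(\varphi)-C' .
\]
Theorem~\ref{thm_He} concludes the proof.
\end{proof}

\section{Checking the condition for large multiplicities}\label{sec_check}

Fix a compact set $\cK\subset\cC$. All estimates in this section are uniform in $N$ and in $\chi\in\cK\cap\cC^{\reg}$. Choose $\delta>0$ with $\delta\rho\le1/2$ on $\Delta$ for all $\chi\in\cK$. We write $x=m-\ell$ and
\[
\lambda(m)=2\tr\ell^{-1}-\langle\ell^{-2},m\rangle,\qquad Q(x)=\tr(\ell^{-2}x^2),\qquad Q'(x)=\tr(\ell^{-3}x^2).
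\]
Thus $\tr m^{-1}=\lambda(m)+Q'(x)+O(|x|^3)$. We also write $Q$ and $Q'$ for the symmetric operators representing the restrictions of these forms to $E$. Note that $Q'\ge2\delta Q$.

\subsection{A first metric}
We reduce the metric on $W$ with potential $\Phi_W=\delta^{-1}\sum\log\det(1+\delta z_iz_i^*)$. Its moment map for $\prod\mathrm U(V_i)$ is $zz^*(1+\delta zz^*)^{-1}$.

The level set $Z_\delta$ is the image of $\mu^{-1}(\chi)$ under the equivariant map $z\mapsto(1-\delta zz^*)^{-1/2}z$. So it is compact and $K$ acts freely on it. For $\delta'$ close to $\delta$, the quotient $GZ_{\delta'}/G$ is an open and compact subset of the connected manifold $GZ_\delta/G$, hence equal to it. Letting the parameter decrease to $0$ shows that $GZ_\delta=W^s$. By \eqref{eq_BG}, the reduction is a K\"ahler form $\omega^0$ on $X$ in the class $\chi$. At a point $z\in Z_\delta$, its map $m$ has the same eigenvalues as $zz^*(1+\delta zz^*)^{-1}$.

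\begin{lem}\label{lem_first}
The scalar curvature of $\omega^0$ satisfies $S\ge N^2\big(\lambda(m)+\delta Q(x)\big)-CN$.
\end{lem}

\begin{proof}
The $i$-th factor of $W$ is an open subset of the Grassmannian of $d_i$-planes in $\C^{N+d_i}$, with its symmetric metric. This metric has non-negative bisectional curvature and Einstein constant $\delta(N+d_i)$. The orbits of $G$ have dimension independent of $N$, so the first term in Lemma~\ref{lem_curv} is at least $\delta N^2\sum d_i-CN$.

On the Grassmannian, the Killing potential $\tr m_i$ satisfies
\[
\square\tr m_i=Nd_i-\delta(N+d_i)\tr m_i,\qquad|\partial\tr m_i|^2=\tr(m_i-\delta m_i^2),
\]
and the eigenvalues of its complex Hessian lie in $[-1,1]$. By \eqref{eq_center} we may take $\xi=N\ell^{-1}$ in Lemma~\ref{lem_curv}. This gives
\[
S\ge N^2\sum_i\Big(\delta d_i+2\ell_i^{-1}(d_i-\delta\tr m_i)-\ell_i^{-2}\tr(m_i-\delta m_i^2)\Big)-CN .
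\]
The sum equals $\lambda(m)+\delta\tr(1-\ell^{-1}m)^2$.
\end{proof}

The function $\Phi^0$ attached to $\omega^0$ is obtained by minimizing $\delta^{-1}\log\det(1+\delta\rho)-\sum\ell_i\log\det\rho_i$ over $G$-orbits. The latter function is proper on $P$, and its restriction to an orbit has positive Hessian on $K\backslash G$. Hence $\Phi^0$ is independent of $N$. It is defined for every $\chi\in\cC$, regular or not, is smooth jointly in $(\rho,\chi)$, and satisfies $\omega_Y>0$ and $m>0$. This is why the local estimates below are uniform over $\cK$.

The minimum of $\Phi^0$ is attained at the scalar $\ell(1-\delta\ell)^{-1}$. We pull $\omega^0$ back by an element of $T^\C$ so that it is attained at $1$.

\subsection{Correction near the central orbit}

\begin{prop}\label{prop_metric}
There is a $U$-invariant K\"ahler form $\omega$ in the class $\chi$ such that
\begin{equation}\label{eq_global}
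S\ge N^2\big(\lambda(m)+\tfrac\delta2Q(x)\big)-CN\quad\text{on }X^\circ,
\end{equation}
and, where $|x|$ is small,
\begin{equation}\label{eq_local}
S=s_N(m)-N^2(Q'-\delta Q)(x)+N\big(\tr(Q^{-1}Q')-\delta r\big)+O(N^2|x|^3+N|x|+1).
\end{equation}
\end{prop}

\begin{proof}
Consider any function $\Phi$ as in Section~\ref{sec_scal} that is independent of $N$. In Proposition~\ref{prop_scal} we have $F=Nh(m)+F_0$, with $F_0$ independent of $N$. By \eqref{eq_orth} and \eqref{eq_lap}, on compact subsets of $Y$,
\begin{equation}\label{eq_exp}
S=s_N(m)-N^2\Gamma-N\Gamma'+O(1),
\end{equation}
where
\begin{align*}
\Gamma&=\langle m^{-1}-\ell^{-1},m_{h(m)}\rangle,\\
\Gamma'&=\square_Yh(m)+\langle m^{-1}-\ell^{-1},m_{F_0}\rangle-\sum_id_i\tr(m_i^{-1}m_{h(m),i}).
\end{align*}
In particular $S=N^2(\lambda(m)+\sigma)+O(N)$, with $\sigma=\tr m^{-1}-\lambda(m)-\Gamma$.

The normal exponential map of the totally geodesic submanifold $G\cdot1$ identifies $P$ with $G\times_KE$. Thus $G$-invariant functions $F$ on $P$ correspond to $K$-invariant functions $\hat F(a)=F(e^a)$ on $E$. Near $1$, we have $F=\hat F\circ\pi$ for a fixed smooth map $\pi$ with differential $\pr_E$ at $1$. By the chain rule, at the point $e^{a/2}$ of $Y$:
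\begin{itemize}
\item $m_F=L(a)\nabla\hat F(a)$, where $L$ is smooth and $L(0)$ is the inclusion of $E$;
\item the Levi form of $F$, in the frame $E\otimes\C$, is $D^2\hat F+O(|a||D^2\hat F|+|\nabla\hat F|)$.
\end{itemize}

Suppose now that $a$ is small and that, for a positive operator $b$ in a fixed compact set,
\begin{equation}\label{eq_jet}
\nabla\hat\Phi(a)=ba+o(|a|),\qquad D^2\hat\Phi(a)=b+o(1).
\end{equation}
Then $\omega_Y$ and $m$ are positive at $e^{a/2}$. Moreover $x=ba+o(|a|)$, and the differential of $x$ with respect to $a$ is $b+o(1)$. Since $\langle\ell^{-1},x\rangle$ vanishes identically, we find $m_{h(m)}=-bQba+o(|a|)$. Hence
\begin{equation}\label{eq_sigma}
\Gamma=\langle QbQ\,ba,ba\rangle+o(|a|^2),\qquad\sigma=\langle(Q'-QbQ)\,ba,ba\rangle+o(|a|^2).
\end{equation}

Apply this first to $\Phi^0$, with $b_0=D^2\hat\Phi^0(0)$. Letting $N\to\infty$ in Lemma~\ref{lem_first} gives $\sigma\ge\delta Q(x)$, so $Q'-Qb_0Q\ge\delta Q$. Put
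\[
b_1=Q^{-1}(Q'-\delta Q)Q^{-1},\qquad b_\tau=(1-\tau)b_0+\tau b_1 .
\]
These operators are positive and $K$-invariant, and $Q'-Qb_\tau Q\ge\delta Q$ for $0\le\tau\le1$.

Choose a smooth $\tau_0\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\kappa>0$, define
\[
\hat\Phi(a)=\hat\Phi^0(a)+\tfrac12\tau(a)\langle(b_1-b_0)a,a\rangle,\qquad\tau(a)=\tau_0\Big(\frac{\log|a|}{\log\kappa}\Big).
\]
We have $|a||\nabla\tau|+|a|^2|D^2\tau|=O(1/|\log\kappa|)$. So \eqref{eq_jet} holds on $|a|\le\kappa$ with $b=b_{\tau(a)}$, uniformly as $\kappa\to0$. Fix $\kappa$ so small that $\omega_Y>0$, $m>0$ and $\sigma\ge\frac\delta2Q(x)$ on this set. Then $\omega=\omega^0+\ddb(\Phi-\Phi^0)$ is K\"ahler on $X$ for every $N$. The bound \eqref{eq_global} follows from \eqref{eq_exp} for $|a|\le\kappa$, and from Lemma~\ref{lem_first} elsewhere.

Convexity of $t\mapsto\Phi(e^{ta})$ gives $|x|\ge c\min(|a|,1)$. So where $|x|$ is small, $a$ is small and $\tau=1$. There $\hat\Phi$ is smooth with Hessian $b_1$ at $0$, and Taylor expansion gives
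\[
\Gamma=(Q'-\delta Q)(x)+O(|x|^3),\qquad\Gamma'=-\tr(b_1^{-1}\cdot b_1Qb_1)+O(|x|).
\]
Since $\tr(Qb_1)=\tr(Q^{-1}Q')-\delta r$, this is \eqref{eq_local}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm_main}}
We first estimate $A_N$. On $\Delta$, with $x=\rho-\ell$, the difference between $s_N$ and its tangent affine function at $\ell$ is
\[
R_N=N\sum_i(N-d_i)\ell_i^{-2}\tr(x_i^2\rho_i^{-1}).
\]
In the variable $y=\sqrt N x\in E$, the normalized measure $v_N\,d\rho$ tends to the Gaussian measure proportional to $e^{-Q(y)/2}dy$, and $R_N/N\to Q'(y)$. The convergence is dominated: use $\langle\ell^{-1},x\rangle=0$, and apply \eqref{eq_elem} and \eqref{eq_dom} with $n=N$ to the eigenvalues of $y_i/\ell_i$. The Gaussian projection of $Q'$ to affine functions is the constant $\tr(Q^{-1}Q')$. Therefore
\[
s_N-A_N=R_N-N\tr(Q^{-1}Q')+o(N)(1+\sqrt N|x|).
\]

For the metric of Proposition~\ref{prop_metric}, we deduce
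\begin{equation}\label{eq_far}
N^{-1}(S-A)\ge\tfrac\delta2NQ(x)-C\sqrt N
\end{equation}
everywhere. Where $|x|$ is small, we get
\begin{equation}\label{eq_near}
N^{-1}(S-A)=\delta\big(NQ(x)-r\big)+O(N|x|^3+|x|)+o(1)(1+\sqrt N|x|).
\end{equation}
By \eqref{eq_orth}, in the same region,
\[
\sum_i(N-d_i)\tr(\ell_im_i^{-1}-1)=NQ(x)+O(N|x|^3+|x|).
\]

Let $\delta'=\delta(r+\frac12)/(r+1)<\delta$. Fix a small $x_0>0$. Let $u$ be a smooth function of $|x|$ with values in $[0,1]$, equal to $1$ for $|x|\le x_0/2$ and to $0$ for $|x|\ge x_0$. We claim that, for large $N$,
\[
N^{-1}(S-A)-\delta'w_u\ge\delta/4 .
\]
For $|x|\le x_0/2$, the left side is $(\delta-\delta')NQ(x)+\delta/2$ up to the errors in \eqref{eq_near}. These are absorbed if $x_0$ is small and $N$ is large. For $x_0/2\le|x|\le x_0$, the left side is at least $\frac12(\delta-\delta')NQ(x)-C\sqrt N$. For $|x|\ge x_0$, we have $w_u=0$ and \eqref{eq_far} applies. This proves the claim, and Theorem~\ref{thm_crit} applies with the weight $N\delta'u$. \qed

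\section{Toric case: reduction to a weighted inequality}\label{sec_restate}

Assume that $G$ is a torus. Then $\cH=\R^p$, and $\Delta=(\ell+E)\cap\R^p_{\ge0}$ is a polytope. We will prove the following statement in Section~\ref{sec_convex}.

\begin{thm}\label{thm_convex}
There is an $N_0$, depending only on $E\subset\R^p$, with the following property. For all $N\ge N_0$ and $\chi\in\cC$, there is a $c>0$ such that
\[
\int_\Delta f\,(s_N-A_N)\,v_N\,d\rho\ge c\int_\Delta f\,v_N\,d\rho
\]
for every continuous convex $f\ge0$ with $f(\ell)=0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_toric}]
The moment polytope of $X_{N,\chi}$ is
\[
\Pi=\Big\{(t_{ij})\in\R_{\ge0}^{p\times N}\ \Big|\ \Big(\sum_jt_{ij}\Big)_i\in\Delta\Big\},
\]
and the $t_{ij}$ are the primitive defining functions of its facets. Write $t_{ij}=\rho_i\varsigma_{ij}$, with $\varsigma$ in the product $\Sigma^p$ of standard $(N-1)$-simplices. Let $\bar\varsigma$ be the barycenter of $\Sigma^p$.

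Let $F\ge0$ be continuous and convex on $\Pi$, with $F(\ell,\bar\varsigma)=0$. Let $f(\rho)$ be the mean of $F(\rho,\cdot)$ over $\Sigma^p$. Let $f_i(\rho)$ be its mean over the facets coming from the $i$-th simplex, and put $f_0(\rho)=F(\rho,\bar\varsigma)$. The functions $f$ and $f_0$ are convex. Up to a positive factor,
\[
\cL(F)=\int_\Delta\Big(N(N-1)\sum_i\frac{f_i-f}{\rho_i}+(s_N-A_N)f\Big)v_N\,d\rho .
\]
Here the affine function of $\Pi$ is $A_N$, because this expression vanishes for affine $F$.

Convexity along rays from the barycenter, in one simplex and then in the product, gives
\[
f_i\ge f\ge f_0,\qquad\sum_i(f_i-f)\ge\frac{f-f_0}{N-1}.
\]
Let $l$ be a supporting affine function of $f$ at $\ell$. By Theorem~\ref{thm_convex}, the $L^1(v_N)$-norms of $f-f_0$ and $f-l$ are at most $C\cL(F)$. So the convex function $f_0-l$ obeys the same bound. Its value and its subgradients at the interior point $\ell$ are then at most $C\cL(F)$ in size. Since $f_0\ge0=f_0(\ell)$, this bounds the coefficients of $l$. Hence $\int_\Pi F\le C\cL(F)$, and
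\[
\int_{\partial\Pi}F\,d\sigma=\cL(F)+\int_\Pi A_NF\le C'\cL(F).
\]
Thus $\Pi$ is uniformly relatively K-stable. The existence of extremal metrics follows from the result recalled in Section~\ref{sec_ext}. For a torus, the definition of $\cC^{\reg}$ is the same for all $N\ge1$, which identifies the K\"ahler cones.
\end{proof}

\section{Proof of the weighted inequality}\label{sec_convex}

\subsection{The Gaussian model}
We need a localized and strict form of Hu's inequality \cite{Hu97} for quadratic forms.

\begin{lem}\label{lem_gauss}
Let $\gamma$ be the standard Gaussian density on $\R^d$, and let $q$ be a positive definite quadratic form with Gaussian mean $\bar q$. There is a $c>0$ such that, for all large $R$ and all continuous convex $f\ge0$ on the closed ball $B_R$ with $f(0)=0$,
\[
\int_{B_R}f\,(q-\bar q)\,\gamma\ge c\int_{B_R}f\,\gamma .
\]
\end{lem}

\begin{proof}
Write $q(z)=\sum q^{ab}z_az_b+2c|z|^2$, with $(q^{ab})\ge0$ and $c>0$. For smooth $v\ge0$ with compact support in the interior of $B_R$, put
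\[
\mathcal Dv=\sum q^{ab}\partial_a\partial_bv-2c\big((d+1)v+z\cdot\nabla v\big).
\]
Then $\int f\,\mathcal Dv=\int\big(\sum q^{ab}f_{ab}+2c(z\cdot\nabla f-f)\big)v\ge0$. Take $v=u\gamma$, where $u$ is a fixed cutoff function of $\log|z|/\log R$, equal to $1$ on $B_{\sqrt R}$. For large $R$,
\[
\mathcal Dv=\big(u(q-\bar q-2c)+O(1/\log R)\big)\gamma\le(q-\bar q-c)\gamma .\qedhere
\]
\end{proof}

\subsection{Separating the scales}
Set $n=N-1$ and $\theta_i=1/\ell_i$. To prove Theorem~\ref{thm_convex}, it is enough to show that every sequence of pairs $(n,\chi)$ with $n\to\infty$ has a subsequence along which the conclusion eventually holds. Limits and constants below refer to such a subsequence.

Use the coordinates $y_i=\sqrt n(\rho_i/\ell_i-1)$. The interior of $\Delta$ becomes the set $\Omega$ defined by $y_i>-\sqrt n$ in the subspace $F_0=\{y\mid(\ell_iy_i)\in E\}$. By \eqref{eq_center}, $\sum y_i=0$ on $F_0$. Up to positive factors, and to an affine function in the second case, $v_N$ and $s_N$ become $e^{-\Psi}$ and $\Lambda$, where
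\[
\Psi=\sum_i\psi(y_i),\qquad\Lambda=\sum_i\theta_ig(y_i).
\]

We may assume that all ratios $\theta_i/\theta_j$ converge in $[0,\infty]$. This splits the indices into levels $I_1,\dots,I_s$. There are numbers $\Theta_k$ such that $\theta_i/\Theta_k$ has a finite positive limit for $i\in I_k$, and $\Theta_{k+1}/\Theta_k\to0$. Set $\Theta_{s+1}=0$. We write $\Psi_k$ and $\Lambda_k$ for the partial sums over $I_k$, and use the subscripts $\le k$ and $>k$ in the same way.

Let $F_k\subset F_0$ be defined by $y_i=0$ for $i\in I_{\le k}$. Let $E_k$ be the orthogonal complement of $F_k$ in $F_{k-1}$. Write $y=\sum y^k$ with $y^k\in E_k$, and let $\nabla_k$ be the gradient along $E_k$. The functions $\Psi_k$ and $\Lambda_k$ depend only on $y^{\le k}$.

\begin{lem}\label{lem_linear}
A unit vector $e\in E_j$ satisfies $|e_i|\le C\theta_i/\Theta_j$ for all $i$.
\end{lem}

\begin{proof}
This is a standard bound for weighted least squares; compare \cite{Ste89}. Let $E'\subset E$ be the fixed subspace where the coordinates in $I_{\le j}$ vanish. The vector $\tilde e=(\ell_ie_i)$ minimizes $\sum\theta_i^2\rho_i^2$ on $\tilde e+E'$. Its coordinates in $I_{\le j}$ are $O(1/\Theta_j)$, so this affine space contains a point of norm $O(1/\Theta_j)$. By Cramer's rule and the Cauchy--Binet formula, the minimizer is a convex combination of the points of $\tilde e+E'$ determined by the vanishing of $\dim E'$ coordinates. All of these have norm $O(1/\Theta_j)$.
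\end{proof}

In particular, a vector $z\in E_{\le k}$ has coordinates $o(|z|)$ outside $I_{\le k}$. Set
\[
\Omega_k=\{z\in E_{\le k}\mid z_i>-\sqrt n\text{ for }i\in I_{\le k}\}.
\]
Since $\sum z_i=0$, we have on $\Omega_k$
\begin{equation}\label{eq_size}
|z|\le C\sqrt n,\qquad g(z_i)\ge cz_i^2\quad(i\in I_{\le k}),\qquad\Lambda_{\le k}(z)\ge c\,\Theta_k|z|^2 .
\end{equation}

We may assume that each $E_k$ converges to a subspace of $\R^{I_k}$, and we identify it with its limit by converging isometries. Let $\nu_k$ be the probability measure on $\Omega_k$ proportional to $e^{-\Psi_{\le k}}dz$. It tends to the standard Gaussian measure, with the domination \eqref{eq_dom}. The function $\Lambda_k/\Theta_k$ tends to a positive definite form $q_k(z^k)$.

Let $\alpha_k$ be the $L^2(\nu_k)$-projection of $\Lambda_{\le k}$ to affine functions, and set
\[
D_k=\Lambda_{\le k}-\alpha_k,\qquad D_0=\alpha_0=0 .
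\]
Thus $D_s$ is a positive multiple of $s_N-A_N$. The next lemma says that distinct levels interact weakly.

\begin{lem}\label{lem_coupling}
\emph{(i)} For $j<a$, we have $\Theta_j|\nabla_j\Psi_a|\le o(1)\big(\Theta_a|y^{\le a}|+\Lambda_a\big)$.

\emph{(ii)} Fix $M$. Let $y\in F_0$ satisfy $\Lambda_{>k}(y)\le M\Theta_k$, and let $z\in E_{\le k}$ satisfy $|z|\le C\sqrt n$. For large $n$,
\[
\Lambda_{>k}(y+z)\le5\Lambda_{>k}(y)+o(\Theta_{k+1})|z|^2 .
\]
\end{lem}

\begin{proof}
(i) For a unit vector $e\in E_j$, \eqref{eq_elem} gives $\partial_e\Psi_a=\sum_{I_a}e_i\big(y_i^{<a}+y_i^a-g(y_i)/\sqrt n\big)$. By orthogonality, $\sum_{I_a}e_iy_i^a=-\sum_{I_{>a}}e_iy_i^a$. Now apply Lemma~\ref{lem_linear} to each term.

(ii) Let $i\in I_{>k}$. By \eqref{eq_elem} and Lemma~\ref{lem_linear},
\[
\frac{|z_i|/\sqrt n}{1+y_i/\sqrt n}\le C\frac{\theta_i}{\Theta_k}\Big(2+\frac{M\Theta_k}{n\theta_i}\Big)\longrightarrow0 .
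\]
Hence $g(y_i+z_i)\le4g(y_i)+4z_i^2\big(2+g(y_i)/n\big)\le5g(y_i)+8z_i^2$. Multiply by $\theta_i$ and sum.
\end{proof}

\subsection{A preparatory covariance estimate}
The function $D_k$ has size $\Theta_1$, but we must estimate its moments to the much finer precision $\Theta_{k+1}$. In this subsection, $\lesssim$ denotes an inequality up to a factor $C(1+|z|)^C$, where $z$ is the variable.

\begin{lem}\label{lem_cov}
Let $\phi\in C^1(\Omega_k)$ satisfy $|\nabla_j\phi|\lesssim B/\Theta_j$ for all $j\le k$. Let $l$ be either $1$ or a unit linear form on some $E_j$ with $j\le k$. Then
\[
\Big|\int D_k\,l\,\phi\,d\nu_k\Big|\le CB .
\]
\end{lem}

\begin{proof}
Call a function $\vartheta$ on $\Omega_a$ \emph{slow} if $\int\vartheta\,d\nu_a=0$ and $|\nabla_j\vartheta|\lesssim B/\Theta_j$ for $j\le a$. Integrating along segments from the origin shows that a slow function satisfies $|\vartheta|\lesssim B/\Theta_a$.

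If $\vartheta$ is slow on $\Omega_a$, then $\int\vartheta e^{-\Psi_a}dy^a$ is slow on $\Omega_{a-1}$. Indeed, its mean is zero, and for $j<a$ its gradient is
\[
\int(\nabla_j\vartheta-\vartheta\nabla_j\Psi_a)\,e^{-\Psi_a}dy^a .
\]
By Lemma~\ref{lem_coupling}(i) and \eqref{eq_dom}, this is $\lesssim B/\Theta_j+(B/\Theta_a)(\Theta_a/\Theta_j)$ in norm.

As $D_k$ is orthogonal to $l$, we may subtract the mean of $\phi$. Then all the marginals
\[
\phi_a=\int\phi\,e^{-\Psi_{a+1}-\dots-\Psi_k}\,dy^{a+1}\cdots dy^k
\]
are slow. Say that $\beta$ has \emph{type $a$} if it depends only on $y^{\le a}$ and $|\beta|\lesssim1+\sum_{I_{\le a}}g(y_i)$. For such $\beta$, the bound on $\phi_a$ gives
\begin{equation}\label{eq_cov}
|\Cov_{\nu_k}(\beta,\phi)|\le CB/\Theta_a .
\end{equation}

We claim that, if $\beta$ has type $a$ and $\nu_k$-mean zero, then also
\begin{equation}\label{eq_three}
\Big|\int\beta\,l\,\phi\,d\nu_k\Big|\le CB/\Theta_a .
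\end{equation}
If $l=1$, or if $l$ is a form on $E_j$ with $j\le a$, this is \eqref{eq_cov} for $\beta l$. Suppose that $j>a$. Put $\kappa=\int l\phi\,d\nu_k=O(B/\Theta_j)$, and let $\mathbf 1_j$ be the marginal of the constant function $1$. Lemma~\ref{lem_coupling}(i) gives $|\nabla_i\mathbf 1_j|\lesssim\Theta_j/\Theta_i$ for $i\le j$. So $l\phi_j-\kappa\mathbf 1_j$, which is the marginal of $l\phi-\kappa$, is slow on $\Omega_j$. Integrating down to level $a$ proves \eqref{eq_three}.

Write the linear part of $\alpha_k$ as $\sum\Theta_al_a$, with $l_a$ a form on $E_a$. Let $(C_{ja})$ be the block covariance matrix of $\nu_k$. Apply \eqref{eq_cov} with $\phi$ a unit form on $E_j$ and $B=\Theta_j$. It shows that $C_{ja}=O(\Theta_j/\Theta_a)$, and that the equations defining $\alpha_k$ take the form
\[
\sum_a(\Theta_a/\Theta_j)\,C_{ja}\,l_a=O(1)\qquad(j\le k).
\]
The matrix of this system is bounded. Its diagonal blocks tend to the identity, and its blocks with $a>j$ tend to zero. Hence the $l_a$ are bounded. Thus $D_k=\sum_a\Theta_a\beta_a$, where $\beta_a$ has type $a$ and mean zero, and \eqref{eq_three} proves the lemma.
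\end{proof}

\begin{lem}\label{lem_alpha}
On $E_{\le k}$ we have $\alpha_k-\alpha_{k-1}=\Theta_k\big(\bar q_k+o(1)(1+|z|)\big)$.
\end{lem}

\begin{proof}
The left side is the $L^2(\nu_k)$-projection of $\Lambda_k+D_{k-1}$. The projection of $\Lambda_k/\Theta_k$ tends to the constant $\bar q_k$. Up to a bounded factor, each moment of order at most one of $D_{k-1}\,d\nu_k$ has the form
\[
\int D_{k-1}\,l\,\phi\,d\nu_{k-1},\qquad\phi=\int l'e^{-\Psi_k}dy^k,
\]
where $l'$ is $1$ or a unit form on $E_k$. By Lemma~\ref{lem_coupling}(i), Lemma~\ref{lem_cov} applies with $B=o(\Theta_k)$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm_convex}}
A \emph{$k$-slice} is a set $(x+E_{\le k})\cap\Omega$ with $x\in F_k$. We use $z=y^{\le k}$ as coordinate on it. On a slice, write $w\succeq w'$ if
\[
\int f\,(w-w')\,e^{-\Psi}dz\ge0
\]
for all convex $f\ge0$ that are continuous on its closure. By Fubini's theorem, a relation valid on all $(k-1)$-slices is valid on all $k$-slices.

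Let $r_k=\dim E_{\le k}$. We prove by induction on $k$ that, for every $\eta>0$ and all large $n$,
\begin{equation}\label{eq_star}
D_k\succeq\Theta_{k+1}(|z|^2-r_k)-\eta(\Theta_{k+1}+\Lambda_{>k})\quad\text{on every $k$-slice.}
\end{equation}
In words, the first $k$ levels may be replaced by a quadratic form of the size of the next level. For $k=0$ this is trivial.

Assume \eqref{eq_star} for $k-1$. We prove it for $k$ with a given parameter $\eta'\in(0,1]$. We use the hypothesis with a parameter $\eta\le\eta'/2$, to be chosen below. Since $D_k=D_{k-1}+\Lambda_k-(\alpha_k-\alpha_{k-1})$, it gives
\begin{equation}\label{eq_step}
D_k\succeq\Theta_kw(z)-\eta\Lambda_{>k},
\end{equation}
where
\[
w=|z^{<k}|^2-r_{k-1}-\eta+\Theta_k^{-1}\big((1-\eta)\Lambda_k-\alpha_k+\alpha_{k-1}\big).
\]
Let $q=|z^{<k}|^2+q_k$, a positive definite form on $E_{\le k}$. By Lemma~\ref{lem_alpha} and \eqref{eq_size},
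\begin{equation}\label{eq_wprop}
w\to q-\bar q-\eta(1+q_k)\ \text{ locally uniformly},\qquad w\ge c_0|z|^2-C_0\ \text{ on }\Omega_k .
\end{equation}
Here $c_0$ and $C_0$ do not depend on $\eta$. Fix $R_0$ such that $c_0|z|^2-C_0\ge c_0|z|^2/2$ for $|z|\ge R_0$, and put $M=1+10(C_0+1)/\eta'$.

\emph{Slices with $\Lambda_{>k}(x)>M\Theta_k$.} For $|z|\le R_0$ we have $\Lambda_{>k}(x+z)\ge2(C_0+1)\Theta_k/\eta'$. Otherwise Lemma~\ref{lem_coupling}(ii), applied at $x+z$, would give $\Lambda_{>k}(x)\le M\Theta_k$. Together with \eqref{eq_wprop}, this yields the pointwise inequality
\[
\Theta_kw-\eta\Lambda_{>k}\ge\Theta_{k+1}|z|^2-\eta'\Lambda_{>k}
\]
on the whole slice. So \eqref{eq_step} implies \eqref{eq_star} there.

\emph{Slices with $\Lambda_{>k}(x)\le M\Theta_k$.} The following estimates are uniform in $x$. Set
\[
B_x=\Theta_{k+1}+\Lambda_{>k}(x)\le(M+1)\Theta_k .
\]
By Lemma~\ref{lem_coupling}(ii), the slice is $x+\Omega_k$, and $\Lambda_{>k}(x+z)\le5B_x(1+|z|^2)$ on it. Its measure is proportional to $e^{-\Xi}\nu_k$, where $\Xi(z)=\Psi_{>k}(x+z)-\Psi_{>k}(x)$.

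For $a>k$, \eqref{eq_size} gives $\Theta_a|x^{\le a}|\le CB_x$. Hence Lemma~\ref{lem_coupling}(i) yields
\[
\Theta_j|\nabla_j\Xi|\le o(B_x)(1+|z|^2)\qquad(j\le k).
\]
In particular, $\Xi\to0$ locally uniformly. A unit vector $e\in E_{\le k}$ is orthogonal to $x$, so
\[
\partial_e\Xi(0)=-n^{-1/2}\sum_{I_{>k}}e_ig(x_i)=O(n^{-1/2}).
\]
As $\Xi$ is convex and $|z|\le C\sqrt n$, it follows that $\Xi\ge-C$. So Lemma~\ref{lem_cov} applies to $\phi=e^{-\Xi}$ with $B=o(B_x)$.

Put $\tau=\Theta_{k+1}+\eta B_x$. Let $b$ be the $L^2(e^{-\Xi}\nu_k)$-projection of $D_k-\tau(|z|^2-r_k)$ to affine functions. Its coefficients are $o(B_x)$. For the first term this is Lemma~\ref{lem_cov}, and for the second it follows from convergence to the Gaussian measure. By \eqref{eq_step}, for large $n$,
\[
\widetilde D:=D_k-\tau(|z|^2-r_k)-b\ \succeq\ \Theta_k\big(w-C_M\eta(1+|z|^2)\big),
\]
where $C_M$ does not depend on $\eta$.

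Choose $R$ large, and then $\eta$ small. By \eqref{eq_wprop}, the last bracket is at least $1$ outside $B_R$, and is as close as we wish to $q-\bar q$ on $B_R$. The density of $e^{-\Xi}\nu_k$ tends uniformly to $\gamma$ on $B_R$. Lemma~\ref{lem_gauss} therefore gives, on the slice,
\begin{equation}\label{eq_coercive}
\int f\,\widetilde D\,e^{-\Psi}dz\ge c\,\Theta_k\int f\,e^{-\Psi}dz\qquad\text{for convex }f\ge0\text{ with }f(x)=0 .
\end{equation}

The function $\widetilde D$ is orthogonal to affine functions on the slice. Subtracting from any convex $f$ a supporting affine function at $x$, we conclude that $\widetilde D\succeq0$. Hence
\[
D_k\succeq\tau(|z|^2-r_k)+b\ge\Theta_{k+1}(|z|^2-r_k)+\eta B_x\big(\tfrac12|z|^2-r_k-1\big).
\]
The last term is non-negative if $|z|^2\ge2r_k+2$. Otherwise Lemma~\ref{lem_coupling}(ii), applied at $x+z$, gives $B_x\le5\big(\Theta_{k+1}+\Lambda_{>k}(x+z)\big)$. So \eqref{eq_star} holds with the parameter $\eta'$, provided that we also require $5(r_k+1)\eta\le\eta'$. This completes the induction.

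For $k=s$, the only slice is $\Omega$. There $x=0$, $B_x=0$ and $\widetilde D=D_s$. Thus \eqref{eq_coercive} is the conclusion of Theorem~\ref{thm_convex}. \qed

\section{Constant scalar curvature and examples}\label{sec_ex}

\begin{proof}[Proof of Corollary~\ref{cor_csck}]
The extremal vector field comes from $T$, and its potential is $A_N(m)$ by Proposition~\ref{prop_scal}. So the extremal metric is cscK exactly when $A_N$ is constant on $\Delta$, which is the barycenter condition. If $A_N$ is not constant, the Futaki invariant is non-zero on $\operatorname{Lie}T$. Then there is no cscK metric, and for rational $\chi$ some product test configuration destabilizes. Conversely, a cscK polarization is K-polystable by \cite{BDL20}. If the center of $G$ has dimension $p$, then $\fp$ contains all scalars. The traces $\tr\rho_i$ are then constant on $\Delta$, and so is $A_N$.
\end{proof}

\subsection{Quiver moduli}
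Consider a connected quiver without oriented cycles, and a positive dimension vector $\mathbf d$. Take $G=(\prod_v\GL_{\mathbf d_v})/\C^*$, with one summand $\Hom(\C^{\mathbf d_v},\C^{\mathbf d_{v'}})$ for each arrow $v\to v'$. A function on the vertices that increases along arrows gives a central subgroup with positive weights. By \cite{Kin94}, $X_{N,\chi}$ is the moduli space of $\chi$-semistable representations of the quiver in which each arrow is repeated $N$ times.

A parameter $\chi\in\cC$ lies in $\cC^{\reg}$ if it does not vanish on any dimension vector strictly between $0$ and $\mathbf d$. For every such $\chi$, the moduli space has an extremal metric in the class $\chi$ once $N$ is large. If the underlying graph of the original quiver is a tree, the center of $G$ has dimension $p$, and the metric is cscK.

For instance, take $p$ vertices of dimension one, each with an arrow to a single vertex of dimension $k$. The moduli space is
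\[
\mathbb P(\C^k\otimes\C^N)^p/\!\!/\,\mathrm{PGL}_k ,
\]
which has Picard rank $p$. Fix real weights $a_1,\dots,a_p>0$ such that no partial sum equals $\frac jk\sum a_i$ with $0<j<k$. For all large $N$, the corresponding K\"ahler class contains a cscK metric, however unequal the weights are.

\subsection{Toric manifolds}
Let $X_1=\C^p/\!\!/G$ be a projective toric manifold, and let $X_N=(\C^p)^{\oplus N}/\!\!/G$. The fan of $X_N$ is obtained from that of $X_1$ by iterated simplicial wedges \cite{BBCG15}. The manifold $X_1$ is a component of the fixed locus of a subtorus acting on $X_N$, and restriction identifies the two K\"ahler cones. By Theorem~\ref{thm_toric}, there is therefore a single toric manifold $X_N$ with the following property. Every K\"ahler class on $X_1$ is the restriction of the class of an extremal metric on $X_N$, for which $X_1$ is totally geodesic.

This applies in particular to the toric manifolds of \cite{Don02,HSY24}, which have classes without extremal metrics. These examples also show that a lower bound on $N$ is needed in both theorems.

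\end{document}
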